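\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bA}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
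\newcommand{\fu}{\mathfrak u}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\wt}{\widetilde}

\title{A converse theorem with poles for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse theorem for $\GL_n$ over a number field in which every twisted $L$-function is allowed to have poles. Suppose that the twists of an irreducible admissible representation by cuspidal representations of rank at most $n/2$ satisfy their functional equations, and that in each rank their poles are cancelled by one polynomial in the infinitesimal character of the twist. Then the representation is automorphic once its archimedean components are made generic. Nothing is assumed about the residues. For generic representations, this characterizes automorphy, cuspidal or not.
\end{abstract}

\maketitle
\tableofcontents

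\section{Introduction}

\subsection{Converse theorems and poles}

A converse theorem recognizes an automorphic representation from the analytic behavior of its twisted $L$-functions. Let $F$ be a number field with ad\`ele ring $\bA$, and let $\Pi=\bigotimes'\Pi_v$ be an irreducible admissible representation of $\GL_n(\bA)$. We always make the two usual assumptions. The central character of $\Pi$ is trivial on $F^\times$. There is a constant $C$ such that, for almost all $v$, the Satake eigenvalues of $\Pi_v$ have absolute value between $q_v^{-C}$ and $q_v^{C}$. The basic result is the following \cite{CPS94,CPS99}.

\begin{theorem}[Cogdell--Piatetski-Shapiro]
Let $n\ge3$. Suppose that for every cuspidal representation $\tau$ of $\GL_r(\bA)$ with $r\le n-2$, the complete $L$-function $L(s,\Pi\times\tau)$ is entire, is bounded in vertical strips and satisfies its functional equation. Then $\Pi$ is cuspidal automorphic.
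\end{theorem}

The $L$-functions of Eisenstein series have poles. A criterion which covers them must therefore be a \emph{converse theorem with poles}. For $\GL_2$, such theorems were proved by Li \cite{Li81} and by Booker and Krishnamurthy \cite{BK11,BK13}.

For $n\ge3$, the published converse theorems known to us require each twist that they use to be entire. This includes the theorem with unramified twists in \cite{BK16}. When only finitely many twists have poles, one can avoid them by twisting with a highly ramified character \cite[\S3]{CPS02}. That device gives nothing when poles are permitted for all twists, however ramified. In this article we prove a converse theorem for every $n$ in which they are.

\subsection{The main result}

\subsubsection{The representation $\Pi^\circ$}

Fix $n\ge2$. We call a representation \emph{automorphic} if it is a subquotient of the space of automorphic forms. A cuspidal representation is \emph{normalized} if its central character is trivial on $\R_{>0}$, embedded diagonally at the archimedean places.

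Each $\Pi_v$ is the Langlands quotient of a standard module. That module has a unique irreducible subrepresentation $\Pi_v^\circ$, which is generic (\S\ref{ssec:Whittaker}). We put
\[
\Pi^\circ=\bigotimes_{v\mid\infty}\Pi_v^\circ\otimes{\bigotimes_{v<\infty}}'\,\Pi_v .
\]
Thus $\Pi^\circ=\Pi$ as soon as the archimedean components of $\Pi$ are generic.

\subsubsection{The main result}

\begin{theorem}[Theorem \ref{thm:main}, simple form]\label{thm:simple}
Let $p$ be a non-zero polynomial in one variable. Suppose that for every normalized cuspidal representation $\tau$ of $\GL_r(\bA)$ with $1\le r\le n/2$:
\begin{enumerate}
\item $L(s,\Pi\times\tau)$ and $L(s,\Pi^\vee\times\tau^\vee)$ continue meromorphically to $\C$, and
\[
L(s,\Pi\times\tau)=\epsilon(s,\Pi\times\tau)L(1-s,\Pi^\vee\times\tau^\vee);
\]
\item $p(s)L(s,\Pi\times\tau)$ is entire and of finite order in vertical strips.
\end{enumerate}
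Then $\Pi^\circ$ is automorphic.
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item The poles may lie in any finite set, inside or outside the critical strip, and their residues are unrestricted. For $n\ge3$ we know of no published result of this kind, even with $p(s)=s(s-1)$ and with twists of all ranks $r<n$.
\item It can happen that every twist has a pole, and that $\Pi$ itself is not automorphic. We give an example in \S\ref{ssec:example}. So the passage to $\Pi^\circ$ is necessary. The same replacement is used for entire $L$-functions in \cite[\S3.1]{BK16} and \cite{LZ26}.
\item The range $r\le n/2$ is the one conjectured by Jacquet for entire $L$-functions, that is, for $p=1$; see \cite{CPS99,JL16}. The local form of that conjecture is a theorem of Chai \cite{Cha19} and Jacquet--Liu \cite{JL18}.
\item Our proof needs $p$ to be independent of $\tau$, and it uses twists of arbitrary ramification.
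\end{itemize}
\end{remark}

\subsubsection{A more precise formulation}

The poles may also move with $\tau$, as long as they move algebraically. Let $\cZ_r$ be the center of the complexified enveloping algebra of $\GL_r(F\otimes_\Q\R)$. For $z\in\cZ_r$, let $z(\tau,s)$ be the scalar by which $z$ acts on $\tau\otimes|\det|^s$. It is a polynomial in $s$. Consider the two functions
\[
z(\tau,s)L(s,\Pi\times\tau),\qquad z(\tau,s)\,\epsilon(s,\Pi\times\tau)L(1-s,\Pi^\vee\times\tau^\vee),
\]
defined for $\re s\gg0$ and for $\re s\ll0$ respectively. We say that $L(s,\Pi\times\tau)$ is \emph{$z$-nice} if they are restrictions of one entire function of finite order in vertical strips. This condition does not change when $\tau$ is twisted by a power of $|\det|$.

\begin{theorem}\label{thm:main}
Suppose that for each $1\le r\le n/2$ there is a non-zero $z_r\in\cZ_r$ such that $L(s,\Pi\times\tau)$ is $z_r$-nice for every cuspidal representation $\tau$ of $\GL_r(\bA)$. Then $\Pi^\circ$ is automorphic.
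\end{theorem}

In geometric terms, attach to a pole $s_0$ of $L(s,\Pi\times\tau)$ the infinitesimal character of $\tau\otimes|\det|^{s_0}$. We require only that these points are not Zariski dense and that the orders of the poles are bounded.

If $z_r(\tau,\cdot)$ vanishes identically, nothing is asked of $\tau$, not even a functional equation. Hence one may omit all essentially self-dual twists of rank at least $3$, since the third central moment of their infinitesimal characters vanishes. If $F\ne\Q$, one may likewise omit all characters of finite order, and with them $L(s,\Pi)$ itself.

\subsection{Two consequences}

For generic representations the criterion is also necessary.

\begin{corollary}\label{cor:iff}
Suppose that every $\Pi_v$ is generic. The following are equivalent:
\begin{enumerate}
\item $\Pi$ is automorphic;
\item the hypothesis of Theorem \ref{thm:simple} holds for some $p$;
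\item the hypothesis of Theorem \ref{thm:main} holds.
\end{enumerate}
\end{corollary}

Booker \cite{Boo03} showed that the $L$-function of a non-automorphic irreducible two-dimensional Artin representation over $\Q$ has infinitely many poles. In dimension three, over any number field, we obtain a statement about the family of twists.

\begin{corollary}\label{cor:Artin}
Let $\rho$ be a three-dimensional Artin representation of $F$ which is not automorphic. Let $\chi$ run over the normalized id\`ele class characters. Then either infinitely many distinct complex numbers occur as poles of the complete $L$-functions $L(s,\rho\otimes\chi)$, or the orders of their poles are unbounded.
\end{corollary}

\subsection{The strategy of the proof}

As in \cite{CPS94}, we sum Whittaker functions over a mirabolic subgroup. This produces a linear functional $V$ which is invariant under the stabilizer of a line in $F^n$. In the presence of poles, $V$ is not invariant under $\GL_n(F)$, because the degenerate Fourier terms are missing. We do not try to reconstruct those terms from the residues.

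Instead, let $A$ be the enveloping algebra at infinity modulo the infinitesimal character. It is a domain, filtered by finite-dimensional subspaces $A_k$, and it acts on functionals. The first half of the proof gives the following.

\begin{proposition}[Corollary \ref{cor:bounded}]
There is an integer $k$ such that, for every $\gamma\in\GL_n(F)$, the functional $\gamma V-V$ is killed by a non-zero element of $A_k$.
\end{proposition}

To prove it we first remove the polar terms by an invariant differential operator, a device which goes back to Selberg and Maass \cite{Maa71}. The argument of \cite{CPS99} then controls one Fourier coefficient of $\gamma V-V$. We pass from this coefficient to the whole functional by an exchange of roots and a dimension count in $A$. The same count disposes of the degenerate terms.

The second half is a rigidity argument. By the proposition, the finite-dimensional space $A_kV$ meets each of its translates under $\GL_n(F)$. A linear version of Neumann's separation lemma turns this into a finite-dimensional space of functionals which is \emph{stable} under $\GL_n(F)$. We show that the action on this space is algebraic. The space therefore defines automorphic forms, and we check that they have the required Whittaker coefficients.

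\subsection{The structure of this article}

Notation and known facts are collected in \S\ref{sec:prelim}. The hypothesis on $L$-functions is used in \S\ref{sec:compare}. We prove invariance modulo torsion in \S\ref{sec:torsion}, and we construct the automorphic forms in \S\ref{sec:rigid}. Appendix \ref{app} contains the lemma from linear algebra.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notations}

\begin{itemize}
\item We put $d=[F:\Q]$, $F_\infty=F\otimes_\Q\R$ and $m=\lfloor n/2\rfloor$. We fix a non-trivial character $\psi$ of $F\backslash\bA$.
\item We write $G_r=\GL_r$ and $G=G_n$. For $r\le n$, the group $G_r$ sits in the upper left corner of $G$. The standard basis of column vectors is $e_1,\dots,e_n$, and $E_{ij}$ are the matrix units.
\item $N_r\subset G_r$ is the upper unitriangular subgroup, $N=N_n$, and $\psi(u)=\psi(\sum_i u_{i,i+1})$ for $u\in N_r(\bA)$.
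\item $w_r\in G_r$ is the antidiagonal permutation matrix. We put $w=\diag(1_m,w_{n-m})$, $g^\iota={}^tg^{-1}$ and $|g|=|\det g|$.
\item $P$ and $Q$ are the standard parabolic subgroups of $G$ of types $(n-1,1)$ and $(1,n-1)$. The standard maximal compact subgroup of $G(\bA)$ is $K$.
\item For an $F$-subgroup $H$ of $G$, we put $[H]=H(F)\backslash H(\bA)$. It has volume one if $H$ is unipotent. We put $H_\C=H(F\otimes_\Q\C)$ and denote its Lie algebra by the gothic letter. Thus $\fg=\mathfrak{gl}_n(\C)^d$. If $H$ is connected, then $H(F)$ is Zariski dense in $H_\C$.
\item Let $\|x\|$ be the standard ad\`elic height of a row vector, invariant under the maximal compact subgroup. For $h\in G_r(\bA)$ put
\[
\alpha(h)=\max_{0\ne x\in F^r}\|xh\|^{-1}.
\]
By reduction theory, $\alpha(h)|h|^{1/r}$ is bounded below, and its powers measure moderate growth on $[G_r]$ modulo the center.
\end{itemize}

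\subsection{Whittaker model}\label{ssec:Whittaker}

Let $\Xi_v$ be the standard module with Langlands quotient $\Pi_v$. At archimedean places we use Casselman--Wallach completions. The module $\Xi_v$ has a Whittaker functional, unique up to a scalar, and the map to its Whittaker model is injective \cite{JS83}, \cite[Lemmas 2.4, 2.5]{Jac09}. Hence its unique generic constituent $\Pi_v^\circ$ is its only irreducible subrepresentation.

Let $\Xi_\infty$ be the completed tensor product of the $\Pi_v^\circ$ for $v\mid\infty$. Put $\Xi_f=\bigotimes'_{v<\infty}\Xi_v$ and $\Xi=\Xi_\infty\otimes\Xi_f$. The module $\Xi_\fin$ of $K$-finite vectors has $\Pi^\circ$ as a quotient. Let $\lambda$ be the product of the local Whittaker functionals, and put
\[
W_\xi(g)=\lambda(g\xi),\qquad \wt W_\xi(g)=W_\xi(w_ng^\iota).
\]
We use the notation $\wt W$ in the same way for local Whittaker functions and for $G_m$.

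We recall the gauge estimate \cite[\S\S2, 12]{JPSS79}, \cite[\S3]{Jac09}. Fix $\xi_f\in\Xi_f$. There are $M>0$ and a compact set $\Omega\subset\bA_f$ with the following property. Let $\xi=\xi_\infty\otimes\xi_f$, and let $W$ be $W_\xi$ or $\wt W_\xi$. For every $B>0$,
\begin{equation}\label{eq:gauge}
|W(tk)|\ll\prod_{i=1}^{n-1}|x_i|^{-M}\,\mathbf 1_\Omega(x_{i,f})\,(1+\|x_{i,\infty}\|_\infty)^{-B}.
\end{equation}
Here $k\in K$, $t=\diag(t_1,\dots,t_n)$ with $t_n=1$, $x_i=t_i/t_{i+1}$, and $\|\cdot\|_\infty$ is a norm on $F_\infty$. The implied constant is a continuous seminorm of $\xi_\infty$.

\subsection{Rankin--Selberg integrals}\label{ssec:RS}

For a matrix $x$ of size $(n-m-1)\times m$, put
\[
\bar n(x)=\begin{pmatrix}1_m&&\\x&1_{n-m-1}&\\&&1\end{pmatrix}.
\]
Let $\tau_v$ be a standard module of $G_m(F_v)$. Let $W$ be a $\psi_v$-Whittaker function of $\Xi_v$, and let $W'$ be a $\psi_v^{-1}$-Whittaker function of $\tau_v$. Set
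\begin{align*}
\Psi(s,W,W')&=\int_{N_m\backslash G_m}W(h)W'(h)|h|^{s-\frac{n-m}2}\,dh,\\
\Psi'(s,W,W')&=\int_{N_m\backslash G_m}\int W(h\bar n(x))W'(h)|h|^{s-\frac{n-m}2}\,dx\,dh .
\end{align*}
By \cite[Theorem 2.7, \S9]{JPSS83} and \cite[\S2]{Jac09}, these integrals converge for $\re s\gg0$ and continue meromorphically. Moreover there is an entire function $e_v$, of finite order in vertical strips, such that
\begin{equation}\label{eq:local}
\begin{split}
\Psi(s,W,W')&=e_v(s)L(s,\Pi_v\times\tau_v),\\
\Psi'(1-s,\wt W(\cdot\,w),\wt{W'})&=\omega_{\tau_v}(-1)^{n-1}e_v(s)\,\epsilon(s,\Pi_v\times\tau_v,\psi_v)L(1-s,\Pi_v^\vee\times\tau_v^\vee).
\end{split}
\end{equation}
The local factors are those of the Langlands quotients. For normalized unramified data, $e_v=1$. The same statements hold with any $r<n$ in place of $m$.

\subsection{Functionals and torsion}\label{ssec:torsion}

\subsubsection{Functionals}

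Let $\cV$ be the space of linear functionals on $\Xi$ which are continuous on each $\Xi_\infty\otimes\xi_f$. The group $G(\bA)$ and the algebra $\cU(\fg)$ act on it by
\[
(g\Lambda)(\xi)=\Lambda(g^{-1}\xi),\qquad (a\Lambda)(\xi)=\Lambda(\check a\xi),
\]
where $a\mapsto\check a$ is the anti-automorphism equal to $-1$ on $\fg$. We have $g(a\Lambda)=(\Ad(g_\infty)a)(g\Lambda)$.

Let $H$ be unipotent, let $\theta$ be a character of $[H]$, and let $\Lambda$ be fixed by $H(F)$. We put
\[
\Lambda_{H,\theta}(\xi)=\int_{[H]}\Lambda(h\xi)\theta(h)^{-1}\,dh .
\]
Similarly, $f_{H,\theta}(g)=\int_{[H]}f(hg)\theta(h)^{-1}dh$ for a left $H(F)$-invariant function $f$.

\subsubsection{The algebra $A$}

The center $\cZ_n$ acts on $\cV$ by a character. Let $A$ be the quotient of $\cU(\fg)$ by the ideal generated by its kernel, with the standard filtration $(A_k)$. Identify $\fg^*$ with $\fg$ by the trace form. Let $\cN\subset\fg$ be the nilpotent cone, an irreducible variety of dimension $\nu=d(n^2-n)$. By Kostant's theorem \cite{Kos63},
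\[
\operatorname{gr}A=\C[\cN].
\]
So $A$ is a domain and $\dim A_k\asymp k^\nu$.

For a left ideal $I$, let $Z(I)\subset\cN$ be the zero set of its symbols. Then
\begin{equation}\label{eq:Hilbert}
\dim A_k/(I\cap A_k)=O(k^{\dim Z(I)}).
\end{equation}
Thus $I\ne0$ if and only if the left side is $O(k^{\nu-1})$. In particular, a finite intersection of non-zero left ideals is non-zero.

Call $\Lambda\in\cV$ \emph{torsion} if its annihilator in $A$ is non-zero, that is, if $\dim A_k\Lambda=O(k^{\nu-1})$. The torsion functionals form a subspace $\cV_\tor$, stable under $A$ and $G(\bA)$. A finite-dimensional subspace of $\cV_\tor$ has non-zero annihilator.

We will often use the following consequence of Zariski density. If $H$ is connected, the annihilator of an $H(F)$-stable subset of $\cV$ is stable under $\Ad H_\C$.

\section{Comparison of two mirabolic series}\label{sec:compare}

\subsection{Statements of the main results}

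\subsubsection{The series}

For $W=W_\xi$ or $\wt W_\xi$, and $1\le j\le n$, put
\[
\Sigma_jW(g)=\sum_{\gamma\in N_{j-1}(F)\backslash G_{j-1}(F)}W(\gamma g).
\]
We write $\Sigma_j|W|$ for the sum of the absolute values.

\begin{lemma}\label{lem:convergence}
For every $b\ge0$ and all sufficiently large $\sigma$,
\[
\Sigma_n|W|(h)\ll\alpha(h)^{-b}|h|^{-\sigma},\qquad h\in G_{n-1}(\bA).
\]
For $\xi=\xi_\infty\otimes\xi_f$ with $\xi_f$ fixed, the implied constant is a continuous seminorm of $\xi_\infty$.
\end{lemma}

This is proved in \S\ref{ssec:convergence}. It allows us to define $U,V,V'\in\cV$ by
\[
U(\xi)=\Sigma_nW_\xi(1),\qquad V(\xi)=\Sigma_n\wt W_{w_n\xi}(1),\qquad V'(\xi)=\Sigma_n\wt W_{w\xi}(1).
\]
The sum defining $U$ runs over the rational points of the mirabolic subgroup modulo $N(F)$. Since the central character is automorphic, $U$ is fixed by $P(F)$. In the same way,
\[
V(\xi)=\sum_{\gamma\in N_{n-1}(F)\backslash G_{n-1}(F)}W_\xi(\diag(1,\gamma))
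\]
is fixed by $Q(F)$, the stabilizer of the line $Fe_1$. Its translate $V'=ww_nV$ is fixed by the stabilizer of the line $Fe_{m+1}$.

\subsubsection{A Fourier coefficient}

Let $Y$ be the unipotent radical of the standard parabolic subgroup of type $(m+1,1,\dots,1)$. The group $Y(F)$ fixes both $U$ and $V'$.

\begin{lemma}\label{lem:unfold}
We have $V_{N,\psi}=\lambda$. For $h\in G_m(\bA)$ we have
\begin{align*}
U_{Y,\psi}(h\xi)&=\Sigma_{m+1}W_\xi(h),\\
V'_{Y,\psi}(h^\iota\xi)&=|h|^{-(n-m-1)}\int\Sigma_{m+1}\wt W_{w\xi}(h\bar n(x))\,dx,
\end{align*}
where $x$ runs over all ad\`elic matrices of size $(n-m-1)\times m$. With absolute values inserted, both right sides are $\ll\alpha(h)^{-b}|h|^{-\sigma}$ for every $b\ge0$ and all large $\sigma$.
\end{lemma}

This is proved in \S\ref{ssec:unfold}. The main result of the section is the following.

\begin{proposition}\label{prop:compare}
Under the hypothesis of Theorem \ref{thm:main}, there is a non-zero $z\in\cZ_m$ such that
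\[
z\,(V'_{Y,\psi}-U_{Y,\psi})=0 .
\]
\end{proposition}

For entire $L$-functions one can take $z=1$, and the proposition is then due to Cogdell and Piatetski-Shapiro \cite{CPS99}; see also \cite[\S2]{JL16}. This section follows their method.

\subsection{Convergence}\label{ssec:convergence}

\begin{proof}[Proof of Lemma \ref{lem:convergence}]
Write $h=utk$ by the Iwasawa decomposition, and put $y_i=|t_i/t_{i+1}|$ with $t_n=1$. For $c\ge1$ and $B$ large, a lattice point count gives
\[
\sum_{\delta\in F^\times}\mathbf 1_\Omega(\delta x_f)(1+\|\delta x_\infty\|_\infty)^{-B}\ll|x|^{-c},\qquad x\in\bA^\times .
\]
By considering the first non-zero coordinate of a rational row vector, we see that
\[
\alpha(h)\le\max_j|t_j|^{-1}=\max_j\prod_{i\ge j}y_i^{-1}.
\]
Let $\delta$ run over the diagonal torus of $G_{n-1}(F)$. Then \eqref{eq:gauge} gives
\[
\alpha(h)^b\sum_\delta|W(\delta h)|\ll\prod_{i=1}^{n-1}y_i^{-c_i}\qquad\text{whenever all }c_i\ge M+b+1 .
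\]
For large $\sigma$ we may take $c_i=i\sigma-2i(n-1-i)$. The right side becomes $|h|^{-\sigma}\delta_0(t)^2$, where $\delta_0$ is the modular character of the Borel subgroup of $G_{n-1}$.

Now sum over $G_{n-1}(F)$ modulo that Borel subgroup. The sum of $\delta_0^2$ is a convergent Eisenstein series. It is $\ll(\alpha(h)|h|^{1/(n-1)})^{b_0}$, with $b_0$ independent of $b$ and $\sigma$. The lemma follows.
\end{proof}

\subsection{Unfolding}\label{ssec:unfold}

\begin{proof}[Proof of Lemma \ref{lem:unfold}]
For a column $c\in\bA^{j-1}$, put $u_j(c)=1+\sum_ic_iE_{ij}$. If $\gamma\in G_{j-1}(F)$ has last row $\ell$, then
\begin{equation}\label{eq:column}
W(\gamma u_j(c)g)=\psi(\pm\ell c)W(\gamma g),
\end{equation}
with the sign $+$ for $W_\xi$ and $-$ for $\wt W_\xi$. So integration over the $j$-th column against $\psi(-c_{j-1})$ turns $\Sigma_jW_\xi$ into $\Sigma_{j-1}W_\xi$. Doing this for $j=n,\dots,m+2$ gives the formula for $U_{Y,\psi}$. Continuing to $j=2$ gives $U_{N,\psi}=\lambda$. The automorphism $g\mapsto w_ng^\iota w_n$ converts this computation into $V_{N,\psi}=\lambda$.

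The group $Y'=(wYw)^\iota$ consists of the matrices $y=\left(\begin{smallmatrix}1_m&0\\x&u\end{smallmatrix}\right)$ with $u\in N_{n-m}$ and with the last row of $x$ zero. Put $\psi'(y)=\psi(u)$, $Y'_j=Y'\cap G_j$ and $W=\wt W_{w\xi}$. For $m+1\le j\le n$, set
\[
J_j(g)=\int_{[Y'_j]}\Sigma_jW(yg)\psi'(y)\,dy .
\]
Then $V'_{Y,\psi}(h^\iota\xi)=J_n(h)$ and $J_{m+1}=\Sigma_{m+1}W$.

Let $j\ge m+2$. For $x\in\bA^m$ put $v(x)=1+\sum_{i\le m}x_iE_{j-1,i}$. An element of $Y'_j$ is uniquely of the form $u_j(c)\,y\,v(x)$, where $c$ is supported in the rows $m+1,\dots,j-1$ and $y\in Y'_{j-1}$. By \eqref{eq:column}, the integral over $c$ keeps exactly those $\gamma$ whose last row is $(x_0,0,\dots,0,1)$ with $x_0\in F^m$. Therefore
\[
J_j(g)=\int_{F^m\backslash\bA^m}\int_{[Y'_{j-1}]}\sum_{x_0\in F^m}\Sigma_{j-1}W\bigl(v(x_0)\,y\,v(x)g\bigr)\psi'(y)\,dy\,dx .
\]
The element $v(x_0)$ normalizes $Y'_{j-1}$ and preserves $\psi'$ on it. Hence
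\[
J_j(g)=\int_{\bA^m}J_{j-1}(v(x)g)\,dx .
\]
By iteration, $J_n(h)=\int\Sigma_{m+1}W(\bar n(x)h)\,dx$. The stated formula follows from $\bar n(x)h=h\bar n(xh)$.

Repeat this computation with $|W|$ and with trivial characters, dropping the unwanted terms at each step. This gives
\[
\int\Sigma_{m+1}|W|(\bar n(x)h)\,dx\le\int_{[Y']}\Sigma_n|W|(yh)\,dy .
\]
The integrand on the right depends only on the upper left block $h'\in G_{n-1}(\bA)$ of $yh$. The first $m$ rows of $h'$ are $(h,0)$, so $\alpha(h')\ge\alpha(h)$. Also $|h'|=|h|$. Lemma \ref{lem:convergence} now gives the bound for $V'_{Y,\psi}$ and justifies the interchanges above. The bound for $U_{Y,\psi}$ follows from $\Sigma_{m+1}|W_\xi|\le\Sigma_n|W_\xi|$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:compare}}

\subsubsection{The element $z$}

By Harish-Chandra, $\cZ_r$ is the ring of polynomials in variables $x_{\kappa,i}$ which are symmetric in $i$ for each $\kappa$. Here $\kappa$ runs over the embeddings $F\to\C$, and $1\le i\le r$. Define
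\[
z_0=\prod_{r=1}^m\prod_Iz_r(x_I)\in\cZ_m,
\]
where $I=(I_\kappa)$ runs over the families of $r$-element subsets of $\{1,\dots,m\}$. Then $z_0\neq0$.

Consider an induced representation $\tau=\tau_1|\cdot|^{s_1}\times\dots\times\tau_l|\cdot|^{s_l}$ of $G_m(\bA)$, where $\tau_i$ is a unitary cuspidal representation of $G_{r_i}(\bA)$. The polynomial $z_0(\tau,s)$ is a multiple of $\prod_iz_{r_i}(\tau_i,s+s_i)$. Hence
\[
L(s,\Pi\times\tau)=\prod_iL(s+s_i,\Pi\times\tau_i)
\]
is $z_0$-nice. We let $z\in\cZ_m$ be the translate of $z_0$ determined by $z(\tau,s-\frac{n-m}2)=z_0(\tau,s)$.

\subsubsection{Zeta integrals}

Take the differences $\re(s_i-s_{i+1})$ large. Then each $\tau_v$ is a standard module. A factorizable $K$-finite section of $\tau$ defines an absolutely convergent Eisenstein series $\varphi$, which is a cusp form if $l=1$. Its $\psi^{-1}$-Whittaker coefficient $W'$ is a product of Whittaker functions of the $\tau_v$.

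Fix a factorizable $\xi\in\Xi$. On $[G_m]$, put
\[
f_1(h)=(zU_{Y,\psi})(h\xi),\qquad f_2(h)=(zV'_{Y,\psi})(h\xi),
\]
and set
\[
I_i(s)=\int_{[G_m]}f_i(h)\varphi(h)|h|^{s-\frac{n-m}2}\,dh .
\]
Since $\check z$ commutes with $G_m(\bA)$, we can apply Lemma \ref{lem:unfold} to $\check z\xi$. It shows that $I_1$ converges absolutely for $\re s\gg0$, and that $I_2$ converges absolutely for $\re s\ll0$.

The same bounds allow us to integrate by parts. This moves $z$ onto $\varphi|\cdot|^{s-(n-m)/2}$, where it acts by $z_0(\tau,s)$. We then unfold, after substituting $h\mapsto h^\iota$ in $I_2$, and obtain
\[
I_1(s)=z_0(\tau,s)\Psi(s,W_\xi,W'),\qquad I_2(s)=z_0(\tau,s)\Psi'(1-s,\wt W_\xi(\cdot\,w),\wt{W'}).
\]
The ad\`elic integrals on the right are the products of the local integrals of \S\ref{ssec:RS}.

The signs in \eqref{eq:local} have product one. Since $L(s,\Pi\times\tau)$ is $z_0$-nice, $I_1$ and $I_2$ are restrictions of one entire function of finite order in vertical strips. By the Phragm\'en--Lindel\"of principle, that function is bounded in vertical strips.

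\subsubsection{Inversion}

For $t>0$, let $g_i(t)$ be the integral of $f_i\varphi$ over $\{h\in[G_m]:|h|=t\}$. It is continuous, and $I_i$ is its Mellin transform up to a shift. After convolving with a smooth compactly supported function on $\R_{>0}$, we may apply Mellin inversion and move the contour. This gives $g_1=g_2$.

On $[G_m]^1=\{|h|=1\}$, the rapidly decreasing function $f_1-f_2$ is thus orthogonal to every $\varphi$ as above. Integrating over the imaginary parts of the $s_i$, we find that it is orthogonal to all pseudo-Eisenstein series built from cuspidal data. These span a dense subspace of $L^2([G_m]^1)$ \cite[II.1.12]{MW95}. Therefore $f_1(1)=f_2(1)$. This is the proposition for factorizable $\xi$, and the general case follows by continuity. \qed

\section{Invariance modulo torsion}\label{sec:torsion}

\subsection{Statements of the main results}

Throughout \S\ref{sec:torsion} we assume the hypothesis of Theorem \ref{thm:main}. Put
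\[
u_0=1+E_{1,m+1},\qquad D=V'-u_0V' .
\]

\begin{theorem}\label{thm:torsion}
The functional $D$ is torsion.
\end{theorem}

\begin{corollary}\label{cor:bounded}
There is an integer $k$ such that, for every $\gamma\in G(F)$, the functional $\gamma V-V$ is killed by a non-zero element of $A_k$.
\end{corollary}

\begin{proof}
The translate $\gamma V$ depends only on the line $F\gamma e_1$. The group $G(F)$ is transitive on ordered pairs of distinct lines. So $\gamma V-V$ is either zero or a $G(F)$-translate of $D$. Finally, $\Ad G(F)$ preserves each $A_k$.
\end{proof}

We prove Theorem \ref{thm:torsion} in \S\ref{ssec:proof_torsion}, after two lemmas.

\subsection{Annihilating a family of translates}

\begin{lemma}\label{lem:spread}
Let $P'=M'N'$ be a parabolic $F$-subgroup of $G$, possibly $G$ itself. Let $S\subset R$ be connected $F$-subgroups of $G$ with $\dim R/S\le\dim N'$. Let $\cD\subset\cV$ be an $S(F)$-stable set, and assume the following.
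\begin{enumerate}
\item $N'(F_\infty)$ acts on all elements of $\cD$ by the same character.
\item $\cD$ is killed by a non-zero $b\in\cU(\fk)$. Here $\fk$ consists of the matrices, in one general linear factor of $M'$, in which a prescribed row or column is zero.
\end{enumerate}
Then some non-zero element of $A$ kills $g\Lambda$ for all $g\in R(\bA)$ and all $\Lambda\in\cD$.
\end{lemma}

\begin{proof}
Let $I$ be the annihilator of $\cD$. By (1),
\[
Z(I)\subset\cN\cap\mathfrak p'=\cN_{M'}\times\fn',
\]
where $\cN_{M'}$ is the nilpotent cone of $\mathfrak m'$. This variety is irreducible of dimension $\nu-d\dim N'$.

The projection $\cN_{M'}\to\fk^*$ is dominant. Indeed, on the relevant factor it forgets one column or row, say the last column. The characteristic polynomial is an affine function of that column. This affine map is bijective when the other columns are those of a companion matrix, and hence when they are generic. So generic values of the other columns can be completed to a nilpotent matrix.

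It follows that the symbol of $b$ does not vanish identically on $\cN\cap\mathfrak p'$. Therefore
\begin{equation}\label{eq:small}
\dim Z(I)\le\nu-d\dim N'-1 .
\end{equation}

Choose a subvariety $O\subset R_\C$ of dimension $d\dim R/S$ such that $S_\C O$ is dense in $R_\C$. A transversal to $S_\C$ at the identity will do. Let $\C[O]_k$ be the span of the products of at most $k$ matrix coefficients of the adjoint representation, restricted to $O$. Its dimension is $\ll k^{\dim O}$. Consider the linear map
\[
A_k\longrightarrow\C[O]_k\otimes A_k/(I\cap A_k),\qquad a\longmapsto\bigl(g\mapsto\Ad(g)a\bmod I\bigr).
\]
By \eqref{eq:Hilbert} and \eqref{eq:small}, its target has dimension $\ll k^{\nu-1}$. For large $k$, its kernel therefore contains some $a\ne0$.

The ideal $I$ is stable under $\Ad S_\C$. By density, $\Ad(g)a\in I$ for all $g\in R_\C$. For $g\in R(\bA)$ and $\Lambda\in\cD$ we conclude that
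\[
a(g\Lambda)=g\bigl((\Ad(g_\infty^{-1})a)\Lambda\bigr)=0 .\qedhere
\]
\end{proof}

\subsection{Fourier expansion and exchange of roots}

\subsubsection{Settings}

Write $i'=m+i$ for $1\le i\le n-m$. For $1\le j\le m$ put $B_j=\{j,j'\}$. These pairs cover $\{1,\dots,n\}$ if $n$ is even. If $n$ is odd, they omit only the index $n$.

For $0\le j\le m$, let $M_j\cong G_{n-2j}$ be the general linear group on the basis vectors with indices outside $B_1\cup\dots\cup B_j$. For $j\ge1$, let $X_j$ be the group of matrices $1+x$, where $x$ is supported in the rows $B_j$ and in the columns outside $B_1\cup\dots\cup B_j$. Put
\[
R_j=X_jM_j,\qquad H_j=X_1\cdots X_j,\qquad H_0=\{1\}.
\]
Then $R_j$ is the subgroup of $M_{j-1}$ which fixes $e_j$ and $e_{j'}$. The group $H_j$ is the unipotent radical of a parabolic subgroup with Levi factor $G_2^j\times M_j$. The group $X_j$ is non-trivial exactly for $j\le l$, where from now on $l=n-m-1$.

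Since $\dim R_j-\dim R_{j+1}=4(n-2j)=2\dim X_j$, we have
\begin{equation}\label{eq:dimR}
\dim R_1-\dim R_j=2\dim H_{j-1}.
\end{equation}

If $n$ is even, let $T$ be trivial. If $n$ is odd, let $T$ be the one-dimensional torus which fixes all $e_{i'}$ and multiplies all $e_j+e_{j'}$, $1\le j\le m$, by the same scalar. It normalizes each $X_j$ and each $M_j$. Put $R=R_1T$. This group preserves the lines spanned by $e_{1'}$ and by $u_0e_{1'}=e_1+e_{1'}$. Hence $R(F)$ fixes $D$.

\subsubsection{Characters}

The formula
\[
\theta(h)=\psi\Bigl(\sum_{i\ne m}h_{i,i+1}\Bigr)
\]
defines a character of each $[H_j]$. Let $1\le j\le l$. The restriction of $\theta$ to $H_{j-1}$ is fixed by $R_jT$.

The characters of $[X_j]$ are $1+x\mapsto\psi(\operatorname{tr}xc)$, where $c$ is a rational matrix of size $(n-2j)\times2$. Let $\theta_c$ be the character of $[H_j]$ which is given by $\theta$ on $H_{j-1}$ and by $c$ on $X_j$. We call $c$ \emph{degenerate} in the following cases:
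\begin{itemize}
\item $n-2j\ge2$ and $c$ has rank at most one;
\item $n-2j=1$ and $c=(c_1,c_2)$ satisfies $c_2(c_1+c_2)=0$.
\end{itemize}
The characters $\theta_c$ with $c$ non-degenerate form a single orbit under $M_j(F)T(F)$, and this orbit contains $\theta$. In the second case, this is because $M_j$ scales both $c_2$ and $c_1+c_2$, while $T$ scales only $c_1+c_2$.

\subsubsection{A vanishing lemma}

\begin{lemma}\label{lem:vanish}
Let $f$ be a continuous function on $[R]$. Suppose that $f_{Y,\psi}=0$, and that $f_{H_j,\theta_c}=0$ for all $1\le j\le l$ and all degenerate $c$. Then $f=0$.
\end{lemma}

\begin{proof}
We first show that $f_{H_l,\theta}=0$. We exchange roots one at a time, in the manner of \cite[\S7.1]{GRS11}.

Let $\mathbf a=(a_1,\dots,a_m)$ satisfy $a_1=1$ and $a_{j+1}-a_j\in\{0,1\}$. Define a partial order on $\{1,\dots,n\}$ by the two chains
\[
1\prec2\prec\dots\prec m,\qquad 1'\prec2'\prec\dots\prec(n-m)',
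\]
together with the relations
\[
i'\prec j\ \text{ if }i<a_j,\qquad j\prec i'\ \text{ if }i>a_j .
\]
This is transitive because $\mathbf a$ is non-decreasing. Let $H_{\mathbf a}$ be the group of matrices $1+\sum_{i\prec j}x_{ij}E_{ij}$. It lies in $R_1$, since $1$ and $1'$ are minimal.

No index lies strictly between two consecutive members of either chain. So $\theta$ is a character of $[H_{\mathbf a}]$. The two extreme cases are
\[
H_{(1,1,\dots,1)}=YN_m,\qquad H_{(1,2,\dots,m)}=H_l .
\]
We prove that $f_{H_{\mathbf a},\theta}=0$ by induction on $\sum a_j$. For $\mathbf a=(1,\dots,1)$ this follows from $f_{Y,\psi}=0$.

For any other $\mathbf a$, let $j$ be the first index with $a_j=a_m$, and put $i=a_j-1=a_{j-1}$. Replacing $a_j$ by $i$ gives another admissible sequence $\mathbf b$. The two orders differ only in two relations: $i'\prec j$ holds for $\mathbf a$, and $j\prec(i+1)'$ holds for $\mathbf b$. In each case no index lies strictly between the two ends. Hence $H=H_{\mathbf a}\cap H_{\mathbf b}$ is normal in both groups. The complements are formed, respectively, by
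\[
x(s)=1+sE_{i',j},\qquad y(t)=1+tE_{j,(i+1)'},
\]
and both preserve $\theta|_H$. We have
\[
x(-s)y(t)x(s)=(1-stE_{i',(i+1)'})\,y(t).
\]
For $s\in F$, the induction hypothesis gives
\[
0=f_{H_{\mathbf b},\theta}(x(s)g)=\int_{F\backslash\bA}f_{H,\theta}(y(t)g)\,\psi(-st)\,dt .
\]
Thus $f_{H,\theta}=0$, and so $f_{H_{\mathbf a},\theta}=0$. This proves that $f_{H_l,\theta}=0$.

Now suppose that $f_{H_j,\theta}=0$ for some $1\le j\le l$. Conjugating by $M_j(F)T(F)$, we get $f_{H_j,\theta_c}=0$ for all non-degenerate $c$. For degenerate $c$ this holds by assumption. So every Fourier coefficient of $f_{H_{j-1},\theta}$ along $[X_j]$ vanishes, and $f_{H_{j-1},\theta}=0$. Descending to $H_0$ gives $f=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:torsion}}\label{ssec:proof_torsion}

We apply Lemma \ref{lem:spread} to each of the coefficients that occur in Lemma \ref{lem:vanish}.

\subsubsection{The degenerate coefficients}

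Fix $1\le j\le l$. Let $\cD_j$ be the set of the $D_{H_j,\theta_c}$ with $c$ degenerate. Take $N'=H_{j-1}$ and $S=H_{j-1}R_jT$. The set $\cD_j$ is $S(F)$-stable and satisfies condition (1). By \eqref{eq:dimR}, $\dim R/S=\dim N'$.

The commutative algebra $\cU(\mathfrak x_j)$ acts on $D_{H_j,\theta_c}$ through a character which depends linearly on $c$. The degenerate $c$ satisfy a non-trivial homogeneous quadratic equation. So $\cD_j$ is killed by a non-zero element of $\cU(\mathfrak x_j)$. Finally, $\mathfrak x_j$ lies in the Lie algebra of the factor $M_{j-1}$, and its $j$-th column is zero. This gives condition (2).

\subsubsection{The coefficient along $Y$}

Put $C=V'_{Y,\psi}-U_{Y,\psi}$. The element $u_0\in N(F)$ normalizes $Y$, preserves $\psi$ on it, and fixes $U$. Hence
\[
D_{Y,\psi}=C-u_0C .
\]
Take $N'=Y$ and $S=Y\cdot(G_m\cap R_1)$. The group $S(F)$ fixes $C$. It also fixes $u_0C$, because $u_0$ normalizes $S$. We have
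\begin{align*}
\dim R&=n(n-2)+(n-2m),\\
2\dim Y&=n(n-1)-m(m+1),\\
\dim(G_m\cap R_1)&=m(m-1).
\end{align*}
Therefore $\dim R/S=\dim Y$.

By Proposition \ref{prop:compare}, $C$ is killed by $z$, and so $u_0C$ is killed by $\Ad(u_0)z$. Both elements lie in $\cU(\fk)$, where $\fk\subset\fg_{m+1}$ consists of the matrices with last row zero. Thus Lemma \ref{lem:spread} applies to $\{C\}$ and to $\{u_0C\}$.

\subsubsection{Conclusion}

A finite intersection of non-zero left ideals is non-zero. So there is a non-zero $a\in A$ which kills every $R(\bA)$-translate of $D_{Y,\psi}$ and of every element of $\cD_1\cup\dots\cup\cD_l$.

For $\xi\in\Xi$, put $f(g)=D(g\check a\xi)$ on $[R]$. For each pair $(H,\chi)$ in Lemma \ref{lem:vanish},
\[
f_{H,\chi}(g)=\bigl(a(g^{-1}D_{H,\chi})\bigr)(\xi)=0 .
\]
That lemma gives $f=0$. In particular $(aD)(\xi)=f(1)=0$, so $aD=0$. \qed

\section{Construction of automorphic forms}\label{sec:rigid}

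\subsection{Statement of the main result}

The next theorem makes no reference to $L$-functions.

\begin{theorem}\label{thm:rigid}
Suppose there is an integer $k$ such that, for every $\gamma\in G(F)$, the functional $\gamma V-V$ is killed by a non-zero element of $A_k$. Then every $W_\xi$ with $\xi\in\Xi_\fin$ is the Whittaker coefficient of an automorphic form, and $\Pi^\circ$ is automorphic.
\end{theorem}

We prove it in \S\ref{ssec:proof_rigid}.

\subsection{Torsion and Whittaker coefficients}

Call $\Lambda\in\cV$ a \emph{Whittaker vector} if $N(F_\infty)$ acts on it by $\psi^{-1}$. The functional $\lambda$ is an example. The next proof uses the grading by height of roots, as in \cite{Kos78}.

\begin{lemma}\label{lem:Whittaker}
A non-zero left ideal $I\subset A$ which is stable under $\Ad Q_\C$ kills no non-zero Whittaker vector.
\end{lemma}

\begin{proof}
Let $\Lambda\ne0$ be a Whittaker vector. The algebra $\fn$ acts on it by a character $\eta$, which is non-zero on each simple root vector and zero on the other root vectors. Extend $\eta$ by zero on the opposite Borel subalgebra $\mathfrak b^-$.

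Under the trace form, each of the $d$ components of $\eta$ is a matrix $\sum c_iE_{i+1,i}$ with all $c_i\ne0$. The nilpotent matrices for which $e_1$ is a cyclic vector form one orbit under the stabilizer of $e_1$. Hence the $Q_\C$-orbit of $\eta$ is dense in $\cN$.

It follows that some $a\in I\cap A_k$ has a symbol $\sigma_k(a)$ which does not vanish at $\eta$. As $I$ is stable under the diagonal torus, we may take $a$ homogeneous for the grading by height. Lift it to a homogeneous element of $\cU(\fg)$ of degree $k$. Only monomials in simple root vectors contribute to $\sigma_k(a)(\eta)$, so the height of $a$ is $k$.

Expand $a$ in Poincar\'e--Birkhoff--Witt monomials $u\,x_1\cdots x_j$, with $u\in\cU(\mathfrak b^-)$ and with positive root vectors $x_i$. Such a monomial kills $\Lambda$ unless every $x_i$ is simple. In that case its height is at most $j$, and $j\le k$. Height $k$ forces $j=k$, so that $u$ is a scalar. Therefore $a\Lambda=\sigma_k(a)(\eta)\Lambda\ne0$.
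\end{proof}

Let $\cE$ be a finite-dimensional algebraic representation of $Q_\C$, and let $\Theta:\cE\to\cV$ be a $Q(F)$-equivariant linear map. Define $\Theta_\psi:\cE\to\cV$ by
\[
\Theta_\psi(e)(\xi)=\int_{[N]}\Theta(u_\infty e)(u\xi)\,\psi(u)^{-1}\,du .
\]

\begin{lemma}\label{lem:noWhittaker}
If $\Theta(\cE)\subset\cV_\tor$, then $\Theta_\psi=0$. In particular, $V$ is not torsion.
\end{lemma}

\begin{proof}
The annihilator $I$ of $\Theta(\cE)$ is non-zero and stable under $\Ad Q_\C$. For $a\in I$ and $u\in N(\bA)$,
\[
\Theta(u_\infty e)(u\check a\xi)=\bigl((\Ad(u_\infty)a)\,\Theta(u_\infty e)\bigr)(u\xi)=0 .
\]
So $I$ kills $\Theta_\psi(\cE)$.

For $u\in N(F_\infty)$ we have $u\,\Theta_\psi(e)=\psi(u)^{-1}\Theta_\psi(ue)$, and $N(F_\infty)$ acts unipotently on $\cE$. If $\Theta_\psi(\cE)$ were non-zero, it would therefore contain a non-zero Whittaker vector. This contradicts Lemma \ref{lem:Whittaker}.

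For the last assertion, take $\cE=\C$ and use $V_{N,\psi}=\lambda\ne0$.
\end{proof}

\begin{lemma}\label{lem:span}
Let $\cE\subset A$ be a non-zero subspace stable under $\Ad G_\C$. Then the vectors $\check e\xi$, with $e\in\cE$ and $\xi\in\Xi_\fin$, span $\Xi_\fin$. In particular, $\cE$ kills no non-zero element of $\cV$.
\end{lemma}

\begin{proof}
The Harish-Chandra module of $\Xi_\infty$ is irreducible, and the vectors $\check e\xi_\infty$ span a submodule of it. If that submodule were zero, the left ideal $A\cE$ would kill $\lambda$, contrary to Lemma \ref{lem:Whittaker}. The last assertion follows from the density of $K$-finite vectors.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}\label{ssec:proof_rigid}

\subsubsection{An invariant subspace}

Let $\gamma\in G(F)$, and let $a\in A_k$ be a non-zero element which kills $\gamma V-V$. Then $aV=a(\gamma V)$, and this functional is non-zero because $V$ is not torsion. Since $\gamma(A_kV)=A_k(\gamma V)$, any two of the spaces $\gamma(A_kV)$ have non-zero intersection.

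By Lemma \ref{lem:Neumann}, there is a non-zero finite-dimensional $G(F)$-stable subspace
\[
\cL\subset\sum_{\gamma\in G(F)}A_k(\gamma V)\subset A_kV\oplus\cV_\tor .
\]
The last sum is direct because $A$ is a domain and $V$ is not torsion.

\subsubsection{The action is algebraic}

Define $\pi:\cL\to A_k$ by $\Lambda\equiv\pi(\Lambda)V$ modulo $\cV_\tor$. As $\gamma V\equiv V$ for all $\gamma\in G(F)$, we have $\pi(\gamma\Lambda)=\Ad(\gamma)\pi(\Lambda)$.

The kernel of $\pi$ is a finite-dimensional $G(F)$-stable subspace of $\cV_\tor$. Its annihilator is non-zero and stable under $\Ad G_\C$. By Lemma \ref{lem:span}, the kernel is zero.

Put $\cE=\pi(\cL)$. This is a non-zero subspace of $A_k$, and by Zariski density it is stable under $\Ad G_\C$. The inverse of $\pi$ is a $G(F)$-equivariant map $\Phi:\cE\to\cV$ such that
\begin{equation}\label{eq:Phi}
\Phi(e)-eV\in\cV_\tor\qquad\text{for all }e\in\cE .
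\end{equation}

\subsubsection{Automorphic forms}

For $e\in\cE$ and $\xi\in\Xi_\fin$, put
\[
\varphi_{e,\xi}(g)=\Phi(\Ad(g_\infty)e)(g\xi),\qquad g\in G(\bA).
\]
This function is left $G(F)$-invariant, smooth and $K$-finite. It has moderate growth, because $\Xi_\infty$ has moderate growth and the elements of $\cL$ are continuous. It is $\cZ_n$-finite, because $\cE\otimes\Xi_\infty$ is admissible. Thus $e\otimes\xi\mapsto\varphi_{e,\xi}$ is an equivariant map from $\cE\otimes\Xi_\fin$ to the space of automorphic forms. Let $\mathcal M$ be its image.

The map $\Theta(e)=eV$ is $Q(F)$-equivariant. Since $\Theta(\Ad(u_\infty)e)(u\xi)=V(u\check e\xi)$, Lemma \ref{lem:unfold} gives $\Theta_\psi(e)=e\lambda$. By \eqref{eq:Phi}, Lemma \ref{lem:noWhittaker} applies to $\Phi-\Theta$. Hence $\Phi_\psi(e)=e\lambda$, and
\[
(\varphi_{e,\xi})_{N,\psi}(g)=\bigl((\Ad(g_\infty)e)\lambda\bigr)(g\xi)=W_{\check e\xi}(g).
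\]
By Lemma \ref{lem:span}, taking the Whittaker coefficient maps $\mathcal M$ onto $\{W_\xi:\xi\in\Xi_\fin\}$. This module is isomorphic to $\Xi_\fin$, which has $\Pi^\circ$ as a quotient. So $\Pi^\circ$ is a quotient of $\mathcal M$. \qed

\subsection{Proofs of the results in the introduction}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:simple}]
Theorem \ref{thm:main} follows from Corollary \ref{cor:bounded} and Theorem \ref{thm:rigid}.

Let $c_r\in\cZ_r$ be the identity matrix of $\mathfrak{gl}_r(F_\infty)$. For normalized $\tau$ we have $c_r(\tau,s)=rds$. Theorem \ref{thm:simple} is therefore the case $z_r=p(c_r/(rd))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
We have just shown that (2) implies (3) and that (3) implies (1). Assume (1). By \cite[Proposition 2]{Lan79}, $\Pi$ is a constituent of some $\sigma_1|\cdot|^{s_1}\times\dots\times\sigma_t|\cdot|^{s_t}$, with each $\sigma_i$ normalized and cuspidal. Let $\Pi'$ be the corresponding isobaric sum. Then
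\[
L(s,\Pi'\times\tau)=\prod_iL(s+s_i,\sigma_i\times\tau).
\]
For normalized $\tau$, the function $L(s,\sigma_i\times\tau)$ satisfies its functional equation, has at most simple poles at $0$ and $1$, and is bounded in vertical strips away from them \cite{MW89,GS01,CPS04}. So $\Pi'$ satisfies (2) with $p(s)=\prod_i(s+s_i)(s+s_i-1)$.

For almost all $v$ we have $\Pi_v=\Pi'_v$. For every $v$, the representation $\Pi_v$ is the generic constituent of the standard module of $\Pi'_v$, hence a submodule of it. So its zeta integrals are among those of that standard module. It follows that $\Pi_v$ and $\Pi'_v$ have the same twisted $\gamma$-factors.

Moreover, the quotients of the zeta integrals of $\Pi_v$ by $L(s,\Pi_v\times\tau_v)$ have no common zero \cite{JPSS83,CPS04}. Hence $L(s,\Pi_v\times\tau_v)/L(s,\Pi'_v\times\tau_v)$ is entire. It has finite order, being a ratio of local factors. So $\Pi$ satisfies (2) with the same $p$.
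\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Artin}]
Let $\Pi_v$ correspond to $\rho_v$ under the local Langlands correspondence \cite{HT01}. Each $\Pi_v$ is tempered, hence generic, and its twisted local factors are those of $\rho_v$. The functions $L(s,\rho\otimes\chi)$ satisfy their functional equations, and by Brauer induction they are quotients of entire functions of finite order \cite{Tat79}.

Suppose that their poles lie in a finite set and have bounded order. Then Theorem \ref{thm:simple} applies with $n=3$, and $\Pi$ is automorphic.
\end{proof}

\subsection{An example}\label{ssec:example}

This is the ad\`elic form of a classical Eichler integral. Let $F=\Q$, and let $\Pi'$ be the cuspidal representation of $G_2(\bA)$ generated by Ramanujan's $\Delta$. The discrete series $\Pi'_\infty$ is the subrepresentation of $|\cdot|^{11/2}\times|\cdot|^{-11/2}$. Let $\Pi_\infty$ be the $11$-dimensional quotient, and put $\Pi_v=\Pi'_v$ for $v<\infty$. Then $\Pi^\circ=\Pi'$, and the two representations have the same twisted $\gamma$-factors.

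Let $\chi$ be a Dirichlet character with $\chi(-1)=(-1)^\varepsilon$ and $\varepsilon\in\{0,1\}$. Comparing gamma factors, we find
\[
L(s,\Pi\times\chi)=(2\pi)^{6-\varepsilon}L(s,\Pi'\times\chi)\prod_{j=0}^{5-\varepsilon}\Bigl(s-\frac{11}2+\varepsilon+2j\Bigr)^{-1}.
\]
So $\Pi$ satisfies the hypothesis of Theorem \ref{thm:simple}. Every twist has a pole at $s=\frac{11}2-\varepsilon$, where the Euler product of $\Pi'\times\chi$ converges.

However, $\Pi$ is not automorphic. Indeed, an automorphic representation which agrees with a cuspidal one at almost all places is equal to it \cite{Lan79,JS81}.

\appendix

\section{Pairwise intersecting subspaces}\label{app}

Neumann's separation lemma \cite{Neu76} says that a group has a finite orbit if some finite set meets all of its translates. We prove the linear statement used in \S\ref{ssec:proof_rigid}. Related results on almost invariant subspaces are due to Wagner \cite{Wag98} and to Kazhdan and Polishchuk \cite{KP21}.

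\begin{lemma}\label{lem:Neumann}
Let a group $\Gamma$ act linearly on a complex vector space. Let $\cC$ be a non-empty $\Gamma$-stable set of subspaces of dimension at most $e$. Suppose that $W\cap W'\ne0$ for all $W,W'\in\cC$. Then $\sum_{W\in\cC}W$ contains a non-zero finite-dimensional $\Gamma$-stable subspace.
\end{lemma}

\begin{proof}
We argue by induction on $e$, the case $e=0$ being vacuous. We may assume that the ambient space is $\sum_WW$ and that it has infinite dimension.

For a finite-dimensional subspace $Z$, the set $\cC_Z=\{W\in\cC:W\not\subset Z\}$ is non-empty. Also $\cC_{Z+Z'}\subset\cC_Z\cap\cC_{Z'}$. Hence the set $\mathfrak U$ of ultrafilters on $\cC$ which contain every $\cC_Z$ is non-empty. It is $\Gamma$-stable.

The subspaces of $Z$ form a compact Hausdorff space, namely a finite disjoint union of Grassmannians. For $\fu\in\mathfrak U$, put
\[
W_{\fu,Z}=\lim_{\fu}\,(W\cap Z).
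\]
This subspace has dimension at most $e-1$, because $\cC_Z\in\fu$. It increases with $Z$, because inclusion is a closed condition. So $W_\fu=\bigcup_ZW_{\fu,Z}$ is a subspace of dimension at most $e-1$. We have $\gamma W_\fu=W_{\gamma\fu}$ for $\gamma\in\Gamma$.

Suppose that a finite-dimensional $Z$ meets every member of $\cC$ non-trivially. Then $0\ne W_{\fu,Z}\subset Z\cap W_\fu$ for every $\fu\in\mathfrak U$. Taking $Z\in\cC$ shows that each $W_{\fu'}$ meets every member of $\cC$ non-trivially. Taking $Z=W_{\fu'}$ then shows that $W_\fu\cap W_{\fu'}\ne0$ for all $\fu,\fu'\in\mathfrak U$. The induction hypothesis now applies to $\{W_\fu:\fu\in\mathfrak U\}$.
\end{proof}

\end{document}
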